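# Rapid Decay Is Not a Quasi-isometry Invariant

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\Gamma$ be a finitely generated group with word length $\tau$. The functions on $\Gamma$ which stay square summable after multiplication by any power of $1+\tau$ form a Fréchet space, and this space depends only on the Cayley graph. The group has the rapid decay property (RD) if the space lies in the reduced C\*-algebra $C^*_r(\Gamma)$. We show that RD is not a quasi-isometry invariant.

For every $m$, we construct two groups of type $F_m$ (so finitely presented if $m\ge2$) with isomorphic Cayley graphs, of which only the first has RD. For the second group, no subalgebra of $C^*_r(\Gamma)$ which contains the group ring and is closed under taking absolute values of coefficients is spectral invariant. We also give a quasi-isometric pair of finitely generated torsion-free groups, only one of which has RD.

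The two groups of type $F_m$ are cocompact lattices in a single totally disconnected group with RD. Thus RD does not pass to cocompact lattices. We prove that it does pass to discrete subgroups of a unimodular totally disconnected group whose length function bounds $Ad$ in a suitable sense. In general the loss is at most the square root of the weight measuring $Ad$, and our examples show that the square root is optimal.

## Contents

- §0. Introduction
- §1. Gauges, Rapid Decay and Solid Subalgebras
  - §1.1. Gauges and Rapid Decay
  - §1.2. An Obstruction to Spectral Invariance
- §2. Gauges that Bound $Ad$ on Totally Disconnected Groups
- §3. Lifting the $ax+b$ Group to a Tree
  - §3.1. The Graph of Boxes
  - §3.2. The Universal Cover
- §4. Two Groups with the Same Cayley Graph
  - §4.1. Stallings–Bieri Groups
  - §4.2. The Second Group
- §5. Cocompact Lattices, and the Best Power of $Ad$
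- §6. Torsion-Free Examples
- Index

## §0 Introduction

Let $\Gamma$ be a finitely generated group, let $\tau$ be its word length, and let $\lambda$ be its left regular representation. Following Jolissaint [Jo 1], one says that $\Gamma$ has the *rapid decay property* (RD) if there are $C$ and $d$ such that
$$\|\lambda(f)\|\le C\,\|(1+\tau)^d f\|_2,\qquad f\in\mathbb C\Gamma. \tag{0.1}$$
In that case the rapidly vanishing $\ell^2$ functions form a dense, spectral invariant Fréchet subalgebra of $C^*_r(\Gamma)$. Inequality (0.1) is used in the proof of the Novikov conjecture for hyperbolic groups [CM], and in the proof of the Baum–Connes conjecture for cocompact lattices in $SL_3(\mathbb R)$ [La 1], [La 2].

The right side of (0.1) involves only the Cayley graph, while the left side involves the group law. It is a long-standing question whether RD is nevertheless a quasi-isometry invariant. A related question is whether RD passes from a locally compact group to its cocompact lattices. (See [Ch], [Sa] and [CPS] for background and open problems.) We answer both questions in the negative.

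We also prove a positive result on lattices, which adapts an idea of Schweitzer [Sc]. When a convolution algebra on a Lie group is defined by decay with respect to a length function, or *gauge*, he asks that the gauge *bound $Ad$*. This means that $\|Ad_g\|$ is at most polynomial in the length of $g$. If no gauge does this, a larger submultiplicative weight is used. His basic example of such a group is the $ax+b$ group.

In §2 we carry this condition over to a group $G$ with a compact open subgroup $K$. The role of $\|Ad_g\|$ is taken by
$$\omega(g)=[K:K\cap gKg^{-1}].$$
If $G$ is unimodular and has RD, we show that every discrete subgroup satisfies
$$\|\lambda(f)\|\le C\,\|(1+\tau)^d\omega^{1/2}f\|_2. \tag{0.2}$$
So RD passes to lattices when $\tau$ bounds $Ad$. Our counterexample, by contrast, lies in a group with RD in which $ax+b$ groups make $\omega$ grow exponentially.

In §3 we lift the $ax+b$ group of a local field to the directed Cayley tree of a free group. In §4 we use $n$ such trees. For $n\ge 2$ and a prime $p\ge\max(3,n-1)$, let $\Gamma_1$ be the kernel of the total exponent sum on a product of $n$ free groups of rank $p$. This group has RD and is of type $F_{n-1}$. Our main result, Theorem 4.2.2, gives a group $\Gamma_2$ with the same Cayley graph as $\Gamma_1$ which contains the lamplighter group $(\mathbb Z/p\mathbb Z)\wr\mathbb Z$. It fails RD for every gauge. Indeed, no decay condition on the absolute values of coefficients yields a spectral invariant subalgebra of $C^*_r(\Gamma_2)$ containing $\mathbb C\Gamma_2$.

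In §5 we realize $\Gamma_1$ and $\Gamma_2$ as cocompact lattices in one group with RD, and we show that the exponent $1/2$ in (0.2) cannot be lowered. In §6 we modify the construction to remove the torsion. The groups obtained there are finitely generated, but not finitely presented.

We now describe the earlier work closest to ours. Several classes of groups with RD are closed under quasi-isometry. Among them are the groups of polynomial growth, which are the only finitely generated amenable groups with RD [Jo 1], the hyperbolic groups [Jo 1], [dlH], and the coarse median groups of finite rank [Bow]. Groups which act properly on a finite dimensional CAT(0) cube complex, with stabilizers of bounded order, have RD [CR]. Our $\Gamma_2$ acts properly on a product of trees, but the orders of its stabilizers are unbounded.

Jolissaint showed that RD passes from a cocompact lattice up to the ambient group [Jo 1, Appendix]. In the other direction, Perrone obtained (0.1) for radial functions [Pe]. Boyer, Pinochet Lobos and Pittet showed that the radial inequality does not imply RD [BPP]. Their example is a non-cocompact lattice in a product of two trees, and there too a lamplighter subgroup is the obstruction. Valette's conjecture [Va] predicts RD for cocompact lattices in semisimple groups. We do not settle it, but our examples show that it cannot follow from RD of the ambient group alone. For other properties which fail to be quasi-isometry invariants, see [Dy] (virtual solvability) and [Ca] (the Haagerup property).

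The pieces of our construction are known. The graph in §3.1 is the Diestel–Leader graph [DL], which is a Cayley graph of a lamplighter group [Wo]. The groups $\Gamma_1$ are due to Stallings [St] and Bieri [Bi]. The metabelian groups $R\rtimes U$ of §4.2 generalize an example of Baumslag [Ba], and their actions on products of trees are studied in [BNW]. The rotation $(3+4i)/5$ in §6 is the one used by Leary and Minasyan [LM]. What we believe to be new is the way these are combined. We arrange $2n$ local fields in a $2\times n$ array, form one lattice along the columns and another along the rows, and then pass to the universal cover of each column.

All group algebras are over $\mathbb C$. We write $\mathbf F_q$ for the free group of rank $q$, and $\mathbb F_p$ for the field with $p$ elements. Local fields are non-archimedean. Cayley graphs are taken with respect to finite symmetric generating sets, and are unlabelled. A group is of type $F_m$ if it has a classifying space with finite $m$-skeleton.

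## §1 Gauges, Rapid Decay and Solid Subalgebras

We fix our terminology and collect the known facts about RD which we need. We then isolate the obstruction that will be present in our examples.

### §1.1 Gauges and Rapid Decay

**Definition 1.1.1.** As in [Sc], a *gauge* on a locally compact group $G$ is a Borel function $\tau\ge0$ with
$$\tau(e)=0,\qquad \tau(g^{-1})=\tau(g),\qquad \tau(gh)\le\tau(g)+\tau(h).$$
A *weight* is a function whose logarithm is a gauge. If $\tau$ is a gauge, then $1+\tau$ is a weight. We say that $G$ has *RD with respect to $\tau$* if, for some $C>0$ and $d\in\mathbb N$,
$$\|\lambda(f)\|\le C\,\|(1+\tau)^df\|_2,\qquad f\in C_c(G). \tag{1.1.2}$$

On a finitely generated group, every gauge is at most a constant multiple of the word gauge (see the proof of [Sc, Thm 1.1.21]). Such a group therefore has RD with respect to some gauge if and only if it satisfies (0.1).

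For a weight $\sigma$ on a discrete group $\Gamma$, let $\mathcal S_2^\sigma(\Gamma)$ be the Fréchet space of functions $f$ for which all the norms $\|\sigma^mf\|_2$, $m\in\mathbb N$, are finite. We identify $x\in C^*_r(\Gamma)$ with the function $x\delta_e\in\ell^2(\Gamma)$. A unital subalgebra of $C^*_r(\Gamma)$ is *spectral invariant* if it contains the inverse of each of its elements which is invertible in $C^*_r(\Gamma)$.

**Theorem 1.1.3.** *The following hold for discrete groups.*

1. *Finitely generated free groups, including $\mathbb Z$, have RD* [Ha].
2. *If $\Gamma$ and $\Gamma'$ have RD with respect to $\tau$ and $\tau'$, then $\Gamma\times\Gamma'$ has RD with respect to $\tau+\tau'$. Every subgroup of $\Gamma$ has RD with respect to the restriction of $\tau$* [Jo 1, §2.1].
3. *If $\Gamma$ is finitely generated and has RD, and $\tau$ is the word gauge, then $\mathcal S_2^{1+\tau}(\Gamma)$ is a dense, spectral invariant Fréchet \*-subalgebra of $C^*_r(\Gamma)$* [Jo 2], [Ji].

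We also use two elementary facts. If $|f|\le F$, then convolution by $f$ on $\ell^2(\Gamma)$ has norm at most that of convolution by $F$. If $f\ge0$ is finitely supported in an amenable subgroup, then $\|\lambda(f)\|=\|f\|_1$, as one sees by testing on Følner sets.

### §1.2 An Obstruction to Spectral Invariance

**Definition 1.2.1.** A subalgebra $\mathcal A$ of $C^*_r(\Gamma)$ is *solid* if it contains $\mathbb C\Gamma$ and contains the pointwise absolute value $|f|$ of each $f\in\mathcal A$. For example, $\mathcal S^\sigma_2(\Gamma)$ is solid whenever it is a subalgebra of $C^*_r(\Gamma)$.

We call $\alpha,w\in\Gamma$ an *affine pair* if they generate an amenable subgroup, and the elements $\alpha$, $w\alpha$, $w^2\alpha$ freely generate a free monoid.

The next proposition follows the arguments of Jolissaint [Jo 1, §3.1] and Jenkins [Je].

**Proposition 1.2.2.** *Assume that $\Gamma$ contains an affine pair. Then $\Gamma$ does not have RD with respect to any gauge, and no solid subalgebra of $C^*_r(\Gamma)$ is spectral invariant.*

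*Proof.* Put
$$f=\tfrac13(\delta_\alpha+\delta_{w\alpha}-\delta_{w^2\alpha}),\qquad \mu=|f|.$$
By freeness, $|f^{*m}|=\mu^{*m}$ is the uniform probability measure on a set of $3^m$ elements, and these sets are disjoint for $m=0,1,2,\dots$.

By amenability $\|\lambda(\mu^{*m})\|=1$, whereas $\|\mu^{*m}\|_2=3^{-m/2}$. Any gauge is $O(m)$ on the support of $\mu^{*m}$. Hence (1.1.2) fails for large $m$.

For $|z|=1$ we have $|1+z-z^2|=|1+\bar z-z|\le\sqrt5$. Applying this to the unitary $\lambda(w)$ gives $\|\lambda(f)\|\le\sqrt5/3<1$. So $\delta_e-f$ has the inverse $\varphi=\sum_m f^{*m}$ in $C^*_r(\Gamma)$. For every $M$,
$$|\varphi|=\sum_{m\ge0}\mu^{*m}\ \ge\ \sum_{0\le m<M}\mu^{*m},$$
and convolution by the last sum has norm $M$. Thus $|\varphi|\notin C^*_r(\Gamma)$. A solid subalgebra therefore contains $\delta_e-f$ but not its inverse. ∎

## §2 Gauges that Bound $Ad$ on Totally Disconnected Groups

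We adapt the condition of [Sc, Def 1.3.9] to groups with a compact open subgroup, and show that it controls the passage of RD to discrete subgroups. In this section $G$ is a locally compact group and $K$ is a compact open subgroup. Left Haar measure is normalized by $|K|=1$. We let $\tau$ be a gauge which is constant on each double coset $KgK$.

**Definition 2.1.** For $g\in G$, define
$$\omega(g)=[K:K\cap gKg^{-1}]=|KgK|. \tag{2.2}$$
This is also the size of the $K$-orbit of $gK$ in $G/K$. Since $KghK\subseteq KgK\cdot KhK$, the function $\omega$ is submultiplicative. Moreover $|gKg^{-1}|=\omega(g^{-1})/\omega(g)$. So $G$ is unimodular exactly when $\omega(g^{-1})=\omega(g)$ for all $g$, and then $\omega$ is a weight. We say that $\tau$ *bounds $Ad$* if $\omega\le C(1+\tau)^d$ for some $C$ and $d$.

**Example 2.3.** Let $G$ be the $ax+b$ group of a local field with ring of integers $\mathcal O$ and residue field of size $q$, and let $K=\mathcal O\rtimes\mathcal O^\times$. If $g$ is multiplication by a uniformizer, then $\omega(g^m)=q^m$ for $m\geq 0$. Since $\tau(g^m)\le m\tau(g)$, no gauge bounds $Ad$. Compare [Sc, §1.4] for the real case.

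The following is a special case of Jolissaint's result on cocompact lattices. We include its short proof.

**Lemma 2.4.** *Let $\Gamma\subseteq G$ be a subgroup which acts simply transitively on $G/K$. Then $\Gamma$ is a cocompact lattice and $G$ is unimodular. If $\Gamma$ has RD with respect to $\tau$, then so does $G$.*

*Proof.* We have $\Gamma\cap K=\{e\}$ and $G=\Gamma K=K\Gamma$, so $\Gamma$ is discrete and cocompact. The number $\omega(g)$ is the cardinality of $\Gamma\cap KgK$, which does not change when $g$ is inverted. So $G$ is unimodular. Haar measure in the coordinates $x=k\gamma$ is then $dk$ times counting measure.

For $f,\xi,\eta\in C_c(G)$ and $k,l\in K$, define functions on $\Gamma$ by
$$f_{k,l}(\gamma)=f(k\gamma l^{-1}),\qquad \xi_l(\gamma)=\xi(l\gamma),\qquad \eta_k(\gamma)=\eta(k\gamma).$$
Then
$$\langle f*\xi,\eta\rangle=\int_G\int_G f(xy^{-1})\xi(y)\overline{\eta(x)}\,dx\,dy=\int_K\int_K\langle f_{k,l}*\xi_l,\eta_k\rangle\,dk\,dl.$$
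By RD for $\Gamma$ and the Cauchy–Schwarz inequality, this has absolute value at most
$$C\Big(\int_K\int_K\|(1+\tau)^df_{k,l}\|_2^2\,dk\,dl\Big)^{1/2}\|\xi\|_2\|\eta\|_2=C\,\|(1+\tau)^df\|_2\,\|\xi\|_2\,\|\eta\|_2.\qquad∎$$

**Theorem 2.5.** *Assume that $G$ is unimodular and has RD with respect to $\tau$. Let $\Gamma$ be a discrete subgroup of $G$. Then there are $C$ and $d$ such that*
$$\|\lambda_\Gamma(f)\|\le C\,\|(1+\tau)^d\omega^{1/2}f\|_2,\qquad f\in\mathbb C\Gamma. \tag{2.6}$$
*In particular, if $\tau$ bounds $Ad$, then $\Gamma$ has RD with respect to $\tau$.*

*Proof.* We may assume $f\ge0$. Let $F(g)$ be the maximum of $f$ on $\Gamma\cap KgK$, or $0$ if this set is empty. Then $F\in C_c(G)$, and (2.2) gives
$$\|(1+\tau)^dF\|_{L^2(G)}\le\|(1+\tau)^d\omega^{1/2}f\|_{\ell^2(\Gamma)}.$$

Let $N$ be the order of the finite group $\Gamma\cap K$. For $\xi\ge0$ in $\mathbb C\Gamma$, put $\xi'=\sum_\gamma\xi(\gamma)1_{K\gamma}$. A point of $G$ lies in $K\gamma$ for at most $N$ values of $\gamma$, so $\|\xi'\|_2^2\le N\|\xi\|_2^2$. Since $F$ is constant on double cosets, for nonnegative $\xi,\eta\in\mathbb C\Gamma$ we have
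$$\langle F*\xi',\eta'\rangle=\sum_{\gamma,\gamma'}F(\gamma\gamma'^{-1})\,\xi(\gamma')\,\eta(\gamma)\ \ge\ \langle f*\xi,\eta\rangle.$$
Hence $\|\lambda_\Gamma(f)\|\le N\|\lambda_G(F)\|$. Now apply (1.1.2) to $F$. ∎

**Corollary 2.7.** *In the situation of Theorem 2.5, let $\sigma=(1+\tau)\omega$. Then $\mathcal S^\sigma_2(\Gamma)$ is a dense Fréchet \*-subalgebra of $C^*_r(\Gamma)$.*

*Proof.* The inclusion follows from (2.6), and the involution is isometric for each norm. Since $\sigma$ is submultiplicative,
$$\|\sigma^m(f*f')\|_2\le\big\|(\sigma^m|f|)*(\sigma^m|f'|)\big\|_2\le C\,\|\sigma^{m+d+1}f\|_2\,\|\sigma^mf'\|_2.\qquad∎$$

## §3 Lifting the $ax+b$ Group to a Tree

Let $E$ be a local field with valuation $v$, ring of integers $\mathcal O$, and residue field of size $q$. Let $A$ be a closed subgroup of $E^\times$ which contains a uniformizer $z$. We construct a locally compact group which acts on the directed Cayley tree of $\mathbf F_q$ and contains $E\rtimes A$.

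### §3.1 The Graph of Boxes

**Definition 3.1.1.** A *box* of *height* $h(B)=m\in\mathbb Z$ is a subset of $E^2$ of the form
$$B=(x+z^m\mathcal O)\times(y+z^{-m}\mathcal O).$$
Let $D$ be the directed graph whose vertices are the boxes, with an edge from $B$ to $B'$ when $h(B')=h(B)+1$ and $B\cap B'\ne\varnothing$. Its base vertex is $B_0=\mathcal O\times\mathcal O$.

To follow an edge, one replaces the first factor by one of its $q$ maximal proper sub-balls, and the second factor by the next larger ball. So every vertex has $q$ outgoing edges, and by symmetry $q$ incoming edges.

The boxes containing a given point form a path in $D$. The points $(x,y)$ and $(0,y)$ lie in a common box, and so do $(0,y)$ and $(0,0)$. Hence $D$ is connected.

Let $S=E^2\rtimes A$ be the group of maps
$$[b,c;u]\colon(x,y)\mapsto(ux+b,\ u^{-1}y+c),\qquad b,c\in E,\ u\in A. \tag{3.1.2}$$
Such a map is an automorphism of the directed graph $D$, and it adds $v(u)$ to all heights. The action is faithful, because every ball of $E$ occurs as a first factor and as a second factor of a box. It is also transitive on boxes. The stabilizer of $B_0$ is the compact open subgroup
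$$S_0=\{[b,c;u]: b,c\in\mathcal O,\ u\in A\cap\mathcal O^\times\}.$$
We write $\mathrm{Aff}$ for the subgroup $\{[b,0;u]\}\cong E\rtimes A$.

**Example 3.1.3.** Let $E=\mathbb F_p((z))$. Let $M\subseteq E^2$ be the $\mathbb F_p$-span of the vectors $e_j=(z^j,z^{-1-j})$, $j\in\mathbb Z$. These vectors map to a basis of $E^2/\mathcal O^2$, so $E^2=M\oplus\mathcal O^2$. The map $[0,0;z]$ sends $e_j$ to $e_{j+1}$. It therefore preserves $M$, and
$$E^2=M\oplus(z^m\mathcal O\times z^{-m}\mathcal O),\qquad m\in\mathbb Z.$$
It follows that the subgroup $L=\{[b,c;z^m]:(b,c)\in M,\ m\in\mathbb Z\}$ of $S$ is simply transitive on boxes.

### §3.2 The Universal Cover

**Definition 3.2.1.** Let $\pi\colon T\to D$ be the universal cover, with a base vertex $o$ over $B_0$. We pull the directions and the height back to $T$. Then $T$ is a tree with $q$ outgoing and $q$ incoming edges at each vertex. As a rooted directed tree it is therefore isomorphic to the Cayley tree of $\mathbf F_q$, and $h$ corresponds to the exponent sum.

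Let $\tilde S$ be the group of automorphisms $g$ of $T$ such that $\pi g=\bar g\pi$ for some $\bar g\in S$. By covering space theory, $g\mapsto\bar g$ is a homomorphism onto $S$. Its kernel is the deck group $\Pi$, a free group which is simply transitive on each fiber of $\pi$. If $\bar g=[b,c;u]$, then $g$ adds $\chi(g)=v(u)$ to all heights.

We give $\tilde S$ the topology of pointwise convergence on vertices. The stabilizer $\tilde S_0$ of $o$ is open, and it maps bijectively onto $S_0$. The inverse of this bijection is given by the action of $S_0$ on paths starting at $B_0$. It is continuous, since the pointwise stabilizer of a finite path is open in $S_0$. So $\tilde S_0$ is compact, and $\tilde S$ is a totally disconnected locally compact group.

The next lemma says that the extension $\tilde S\to S$ splits over the $ax+b$ group.

**Lemma 3.2.2.** *There is a homomorphism $s\colon\mathrm{Aff}\to\tilde S$ with $\overline{s(g)}=g$ for all $g\in\mathrm{Aff}$.*

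*Proof.* Let $D_0$ be the full subgraph of $D$ on the boxes which meet the axis $E\times\{0\}$. It contains $B_0$ and is invariant under $\mathrm{Aff}$. A box in $D_0$ is determined by its first factor, which can be any ball of $E$. The edges of $D_0$ join each ball to its maximal proper sub-balls. Thus $D_0$ is the tree of balls of $E$.

Since $D_0$ is a tree, the component $T_0$ of $\pi^{-1}(D_0)$ containing $o$ is mapped isomorphically onto $D_0$. For $g\in\mathrm{Aff}$, let $s(g)$ be the lift of $g$ which sends $o$ to the vertex of $T_0$ over $gB_0$. Lifts of $g$ permute the components of $\pi^{-1}(D_0)$, so $s(g)$ is the unique lift which preserves $T_0$. By uniqueness, $s$ is a homomorphism. ∎

**Example 3.2.3.** In Example 3.1.3, the preimage $\tilde L$ of $L$ in $\tilde S$ is simply transitive on the vertices of $T$, and it preserves directions. So $T$ is the directed Cayley graph of $\tilde L$ for the $p$ elements which move $o$ along an outgoing edge. As $T$ is a tree, $\tilde L$ is free on these elements. Thus $\tilde S$ contains $\mathbf F_p$, acting on its own Cayley tree.

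## §4 Two Groups with the Same Cayley Graph

We describe a Cayley graph of a Stallings–Bieri group as a level set in a product of trees. We then use §3 to produce a second group which is simply transitive on this level set.

### §4.1 Stallings–Bieri Groups

**Definition 4.1.1.** For $n,q\ge2$, let $SB(n,q)$ be the kernel of the homomorphism $(\mathbf F_q)^n\to\mathbb Z$ which sends every free generator to $1$.

**Theorem 4.1.2** ([St], [Bi], [BB]). *The group $SB(n,q)$ is of type $F_{n-1}$ but not of type $F_n$. In particular it is finitely generated, and it is finitely presented if $n\ge3$.*

This is the main theorem of [BB] for the join of $n$ sets of $q$ points, which is homotopy equivalent to a nonempty wedge of $(n-1)$-spheres. By Theorem 1.1.3, the group $SB(n,q)$ has RD.

**Definition 4.1.3.** Let $T_1,\dots,T_n$ be copies of the rooted directed Cayley tree of $\mathbf F_q$. Let $X=X(n,q)$ be the set of vertex tuples
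$$X=\Big\{(x_1,\dots,x_n):\ x_i\in T_i,\ \sum_ih(x_i)=0\Big\},$$
with base point $o=(o,\dots,o)$. When each $T_i$ is identified with $\mathbf F_q$, the set $X$ becomes $SB(n,q)$.

Choose $\rho$ so large that $SB(n,q)$ is generated by those of its elements which have length at most $\rho$ in $(\mathbf F_q)^n$. Join distinct $x,y\in X$ by an edge if $\sum_id_{T_i}(x_i,y_i)\le\rho$. Then $X$ is a connected locally finite graph, and it is a Cayley graph of $SB(n,q)$. Once $\rho$ is fixed, this graph depends only on the rooted directed trees $T_i$.

### §4.2 The Second Group

Let $E_1,\dots,E_n$ be local fields whose residue fields all have size $q$, with subgroups $A_i\subseteq E_i^\times$ as in §3. We attach a subscript $i$ to the objects of §3 built from $E_i$. Let
$$Y=\Big\{(B^1,\dots,B^n):\ B^i\text{ is a box in }E_i^2,\ \sum_ih(B^i)=0\Big\},$$
with base point $y_0=(B_0,\dots,B_0)$. Then $X(n,q)$ is the full preimage of $Y$ under $\prod_i\pi_i$.

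**Lemma 4.2.1.** *Let $\Lambda$ be a subgroup of $\prod_iS_i$ which preserves $Y$ and is transitive on it. Let $\tilde\Lambda$ be its preimage in $\prod_i\tilde S_i$.*

1. *The group $\tilde\Lambda$ acts on the graph $X(n,q)$ by automorphisms, transitively on vertices. The stabilizer of $o$ maps isomorphically onto the stabilizer of $y_0$ in $\Lambda$.*
2. *The map $\prod_is_i$ embeds $\Lambda\cap\prod_i\mathrm{Aff}_i$ in $\tilde\Lambda$.*

*Proof.* The group $\tilde\Lambda$ preserves the set $X$ and acts isometrically on each $T_i$. So it preserves the edges of $X$. The kernel $\prod_i\Pi_i$ of $\tilde\Lambda\to\Lambda$ is simply transitive on each fiber of $X\to Y$. This gives transitivity on $X$. It also shows that an element of $\Lambda$ which fixes $y_0$ has exactly one lift which fixes $o$. Part (2) follows from Lemma 3.2.2. ∎

**Theorem 4.2.2.** *Let $n\ge2$, let $p\ge\max(3,n-1)$ be a prime, and put $\Gamma_1=SB(n,p)$. There is a group $\Gamma_2$ with the following properties.*

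1. *The graph $X(n,p)$ is a Cayley graph of both $\Gamma_1$ and $\Gamma_2$. Both groups are of type $F_{n-1}$.*
2. *The group $\Gamma_1$ has RD.*
3. *The group $\Gamma_2$ contains $(\mathbb Z/p\mathbb Z)\wr\mathbb Z$. It does not have RD with respect to any gauge, and no solid subalgebra of $C^*_r(\Gamma_2)$ is spectral invariant.*

*In particular, RD is not a quasi-isometry invariant, even among finitely presented groups.*

*Proof.* Part (2) was noted in §4.1.

In the field $\mathbb F_p(t)$, put
$$z_i=t-(i-1)\quad(1\le i<n),\qquad z_n=1/t.$$
Since $p\ge n-1$, these are uniformizers at $n$ distinct places $v_1,\dots,v_n$. Let $E_i=\mathbb F_p((z_i))$ be the completions. Let $U\cong\mathbb Z^{n-1}$ be the multiplicative group generated by $z_1,\dots,z_{n-1}$. It contains $z_n=z_1^{-1}$. Let $A_i$ be the closure of $U$ in $E_i^\times$.

For $j<n$, the element $z_j$ has valuation $1$ at $v_j$, valuation $-1$ at $v_n$, and valuation $0$ at the other places. Hence
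$$u\mapsto(v_1(u),\dots,v_n(u))\ \text{ is an isomorphism of }U\text{ onto }\Big\{m\in\mathbb Z^n:\sum_im_i=0\Big\}. \tag{4.2.3}$$

Let $R=\mathbb F_p[t,z_1^{-1},\dots,z_{n-1}^{-1}]$, so that $U\subseteq R^\times$. Define an $R$-linear map
$$\iota=(\iota_1,\dots,\iota_n)\colon R\to\prod_iE_i,\qquad \iota(r)=(r,\dots,r,tr).$$
By partial fractions, $R$ has an $\mathbb F_p$-basis consisting of the $z_i^{-j}$ (for $i<n$, $j\ge1$) and the $t^{j-1}$ (for $j\ge1$). Modulo $\prod_i\mathcal O_i$, the vector $\iota(z_i^{-j})$ is $z_i^{-j}$ in place $i$ and zero elsewhere. The vector $\iota(t^{j-1})$ is $z_n^{-j}$ in place $n$ and zero elsewhere. So $\iota$ carries our basis to a basis of $\prod_iE_i/\mathcal O_i$, and $\prod_iE_i=\iota(R)\oplus\prod_i\mathcal O_i$. Multiplying by $u$ gives
$$\prod_iE_i=\iota(R)\oplus\prod_iu\,\mathcal O_i,\qquad u\in U. \tag{4.2.4}$$

Now let $\Lambda\subseteq\prod_iS_i$ consist of the tuples
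$$\big([\iota_i(r),\iota_i(r');u]\big)_{i=1}^n,\qquad r,r'\in R,\ u\in U. \tag{4.2.5}$$
This is a subgroup because $\iota$ is $R$-linear. It preserves $Y$ by (4.2.3). The element (4.2.5) sends $y_0$ to the tuple of boxes
$$(\iota_i(r)+u\,\mathcal O_i)\times(\iota_i(r')+u^{-1}\mathcal O_i),\qquad 1\le i\le n.$$
Given a point of $Y$, there is exactly one $u$ which produces its heights, by (4.2.3). By (4.2.4), applied to $u$ and to $u^{-1}$, there is then exactly one $r$ which produces its first factors and exactly one $r'$ which produces its second factors. So $\Lambda$ is simply transitive on $Y$.

Put $\Gamma_2=\tilde\Lambda$. By Lemma 4.2.1(1), it is simply transitive on the vertices of the connected locally finite graph $X$. Hence $X$ is the Cayley graph of $\Gamma_2$ for the finite set of elements which move $o$ to a neighbor. Type $F_{n-1}$ is a quasi-isometry invariant [Al], so (1) follows from Theorem 4.1.2.

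The elements (4.2.5) with $r'=0$ lie in $\prod_i\mathrm{Aff}_i$. They form a copy of the metabelian group $R\rtimes U$ of maps $x\mapsto ux+r$ of $R$. By Lemma 4.2.1(2), this group embeds in $\Gamma_2$. Let $\alpha,w\in\Gamma_2$ correspond to $x\mapsto tx$ and $x\mapsto x+1$. They generate
$$\mathbb F_p[t,t^{-1}]\rtimes\langle t\rangle\cong(\mathbb Z/p\mathbb Z)\wr\mathbb Z.$$
The product $(w^{j_0}\alpha)(w^{j_1}\alpha)\cdots(w^{j_{m-1}}\alpha)$ corresponds to
$$x\mapsto t^mx+j_0+j_1t+\dots+j_{m-1}t^{m-1}. \tag{4.2.6}$$
Since $0,1,2$ are distinct in $\mathbb F_p$, distinct words in $\alpha,w\alpha,w^2\alpha$ give distinct elements. So $\alpha,w$ is an affine pair, and (3) follows from Proposition 1.2.2. ∎

Let $\tau$ denote the distance from $o$ in $X$. Then $\mathcal S_2^{1+\tau}(\Gamma_1)$ and $\mathcal S_2^{1+\tau}(\Gamma_2)$ are the same space of functions on $X$. For the first group law it is a spectral invariant subalgebra of the reduced C\*-algebra, and for the second it is not. Radial functions do not detect the difference.

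**Corollary 4.2.7.** *The group $\Gamma_2$ satisfies (0.1) for all finitely supported functions of the word length $\tau$, although it does not have RD.*

*Proof.* Let $f=\phi\circ\tau$. For either group law, inversion on the group conjugates $\lambda(f)$ to right convolution by $f$. This is the operator on $\ell^2(X)$ with matrix $\phi(d_X(x,y))$. So both sides of (0.1) are the same for $\Gamma_2$ as for $\Gamma_1$. ∎

## §5 Cocompact Lattices, and the Best Power of $Ad$

We place the groups of Theorem 4.2.2 in a common locally compact group, and compare them with Theorem 2.5. We keep the notation of the proof of Theorem 4.2.2. Define
$$G=\Big\{(g_i)\in\prod_i\tilde S_i:\ \sum_i\chi(g_i)=0\Big\}.$$
This is an open subgroup of the product, so it is locally compact and totally disconnected. It acts on the graph $X$, and the stabilizer $K$ of $o$ is compact and open.

The group $G$ contains $\Gamma_2$, so $G/K=X$. By Example 3.2.3 it also contains $\Gamma_1$, as the subgroup $G\cap\prod_i\tilde L_i$. The gauge $\tau(g)=d_X(o,go)$ is constant on double cosets of $K$, and it restricts to a word gauge on each $\Gamma_j$. The compact set $\{\tau\le1\}$ generates $G$. Let $\omega$ be as in (2.2).

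**Theorem 5.1.** *The group $G$ is unimodular and has RD with respect to $\tau$. Both $\Gamma_1$ and $\Gamma_2$ are cocompact lattices in $G$. Thus RD does not pass to cocompact lattices.*

*Moreover, let $\theta\ge0$. There are $C$ and $d$ with*
$$\|\lambda(f)\|\le C\,\|(1+\tau)^d\omega^\theta f\|_2,\qquad f\in\mathbb C\Gamma_2, \tag{5.2}$$
*if and only if $\theta\ge1/2$.*

*Proof.* Both subgroups are simply transitive on $G/K$, and $\Gamma_1$ has RD. So the first paragraph follows from Lemma 2.4 and Theorem 4.2.2. Theorem 2.5 then gives (5.2) for $\theta\ge1/2$.

For the converse, fix $N\ge1$. Let $P_N\subseteq\Gamma_2$ be the subgroup of order $p^N$ corresponding to the translations $x\mapsto x+r$, where $r\in\mathbb F_p[t]$ has degree less than $N$. By (4.2.6), each of its elements has the form
$$(w^{j_0}\alpha)\cdots(w^{j_{N-1}}\alpha)\,\alpha^{-N},\qquad 0\le j_l<p.$$
Hence $\tau\le C_1N$ on $P_N$, with $C_1$ independent of $N$. We claim that
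$$\omega(g)\le p^N(pN)^{n-2},\qquad g\in P_N. \tag{5.3}$$

We must bound the size of the $K$-orbit of $go$. Write $g=(g_i)$, with $g_i=s_i([\iota_i(r),0;1])$. For $i<n$ we have $\iota_i(r)\in\mathcal O_i$, so $g_io=o$. Only the last coordinate matters, and we drop the subscript $n$ from the objects attached to it.

Put $b=tr\in z^{-N}\mathcal O$. The vertex $g_no$ is the endpoint of the lift at $o$ of the path in $D_0$ which passes through
$$z^{-m}\mathcal O\times z^m\mathcal O\quad(m=0,1,\dots,N),$$
and then through
$$(b+z^{-m}\mathcal O)\times z^m\mathcal O\quad(m=N-1,\dots,0).$$
All of these boxes are fixed by the subgroup
$$H=\{[b',c';u]:\ b'\in\mathcal O,\ c'\in z^N\mathcal O,\ u\in A\cap(1+z^N\mathcal O)\}$$
of $S_0$. Therefore the corresponding subgroup of $\tilde S_0$ fixes $g_no$, and
$$\omega(g)\le[S_0:H]=p^N\,[A\cap\mathcal O^\times:A\cap(1+z^N\mathcal O)].$$

The group $A\cap\mathcal O^\times$ is the closure of $U\cap\mathcal O^\times$, which is generated by the $n-2$ elements $1-jz$, $1\le j\le n-2$. Choose $l$ with $N\le p^l<pN$. In characteristic $p$ we have $(1-jz)^{p^l}\in1+z^N\mathcal O$. So the last index is at most $(pN)^{n-2}$, which proves (5.3).

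Finally, apply (5.2) to the characteristic function of $P_N$. We obtain
$$p^N\le C\,(1+C_1N)^d\,(pN)^{(n-2)\theta}\,p^{N\theta}\,p^{N/2}.$$
Letting $N\to\infty$ gives $\theta\ge1/2$. ∎

## §6 Torsion-Free Examples

The group $\Gamma_2$ has large finite subgroups, and one might suspect that they are essential. We show that they are not, by replacing $\mathbb F_p(t)$ with $\mathbb Q(i)$.

**Theorem 6.1.** *There is a finitely generated torsion-free group $\Gamma_3$ which is quasi-isometric to $SB(2,5)\times\mathbb Z^4$, and which does not have RD with respect to any gauge. No solid subalgebra of $C^*_r(\Gamma_3)$ is spectral invariant. The group $SB(2,5)\times\mathbb Z^4$ is torsion-free and has RD.*

*Proof.* The last statement follows from Theorem 1.1.3, since that group lies in a product of free groups.

Let $E_1$ and $E_2$ be the completions of $\mathbb Q(i)$ at the primes $2+i$ and $2-i$. Both residue fields have five elements. Take $A_j=E_j^\times$, and put
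$$R=\mathbb Z[i,\tfrac15],\qquad \zeta=\frac{2+i}{2-i}\in R^\times.$$
Then $v_1(\zeta)=1$, $v_2(\zeta)=-1$, and $\zeta$ has complex modulus one.

By the Chinese remainder theorem, $\mathbb Z[i]/5^N\mathbb Z[i]\cong\mathcal O_1/5^N\mathcal O_1\times\mathcal O_2/5^N\mathcal O_2$. Dividing by $5^N$ and taking the union over $N$, we see that the diagonal map induces an isomorphism
$$R/\mathbb Z[i]\cong E_1/\mathcal O_1\times E_2/\mathcal O_2. \tag{6.2}$$

Let $\Lambda$ be the group of maps $[r,r';\zeta^m]$, with $r,r'\in R$ and $m\in\mathbb Z$, embedded diagonally in $S_1\times S_2$. It preserves $Y$. A point of $Y$ has heights $(m,-m)$, and $[0,0;\zeta^{-m}]$ moves it to a point with heights $(0,0)$. By (6.2), a translation in $\Lambda$ then moves it to $y_0$. So $\Lambda$ is transitive on $Y$. Again by (6.2), the stabilizer of $y_0$ is the translation group $\mathbb Z[i]^2$.

Put $\Gamma_3=\tilde\Lambda$. Its normal subgroup $\Pi_1\times\Pi_2$ and the quotient $\Lambda=R^2\rtimes\mathbb Z$ are torsion-free. Hence $\Gamma_3$ is torsion-free.

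By Lemma 4.2.1, the group $\Gamma_3$ acts transitively on the vertices of $X=X(2,5)$. It also acts on $\mathbb C^2$ through $\Lambda$, by formula (3.1.2). This action is isometric because $|\zeta|=1$. The stabilizer of $o\in X$ maps isomorphically onto $\mathbb Z[i]^2$, so it acts properly and cocompactly on $\mathbb C^2$. Since $X$ is locally finite, the diagonal action of $\Gamma_3$ on $X\times\mathbb C^2$ is proper and cocompact.

The group $SB(2,5)\times\mathbb Z^4$ also acts properly, cocompactly and isometrically on $X\times\mathbb C^2$. By the Švarc–Milnor lemma [BH, Prop I.8.19], both groups are finitely generated and quasi-isometric to this space.

By Lemma 4.2.1(2), $\Gamma_3$ contains the metabelian group $R\rtimes\langle\zeta\rangle$. Let $\alpha$ and $w$ correspond to $x\mapsto\zeta x$ and $x\mapsto x+1$. Formula (4.2.6) holds with $\zeta$ in place of $t$. Now $\zeta$ is a uniformizer of $E_1$, and $0,1,2$ are distinct in its residue field. By uniqueness of $\zeta$-adic expansions, $\alpha,w$ is an affine pair. Proposition 1.2.2 completes the proof. ∎

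By Theorem 4.1.2 and [Al], the groups of Theorem 6.1 are not finitely presented, and those of Theorem 4.2.2 are not of type $F_n$.

**Question 6.3.** Is RD a quasi-isometry invariant among finitely presented torsion-free groups? Is it one among groups with a finite classifying space?

## Index

- affine pair: 1.2.1
- $ax+b$ group: 2.3, 3.2.2
- bounds $Ad$, and the weight $\omega$: 2.1, 2.5, 5.1
- box, height: 3.1.1
- gauge, weight, RD: 1.1.1
- level set $X(n,q)$: 4.1.3
- solid subalgebra: 1.2.1
- Stallings–Bieri group $SB(n,q)$: 4.1.1

## References

[Al] J. M. Alonso, *Finiteness conditions on groups and quasi-isometries*, J. Pure Appl. Algebra **95** (1994).

[BNW] L. Bartholdi, M. Neuhauser and W. Woess, *Horocyclic products of trees*, J. Eur. Math. Soc. **10** (2008).

[Ba] G. Baumslag, *A finitely presented metabelian group with a free abelian derived group of infinite rank*, Proc. Amer. Math. Soc. **35** (1972).

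[BB] M. Bestvina and N. Brady, *Morse theory and finiteness properties of groups*, Invent. Math. **129** (1997).

[Bi] R. Bieri, *Homological Dimension of Discrete Groups*, Queen Mary College Mathematics Notes, 1976.

[Bow] B. H. Bowditch, *Embedding median algebras in products of trees*, Geom. Dedicata **170** (2014).

[BPP] A. Boyer, A. Pinochet Lobos and C. Pittet, *Radial rapid decay does not imply rapid decay*, Ann. Inst. Fourier **73** (2023).

[BH] M. R. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[Ca] M. Carette, *The Haagerup property is not invariant under quasi-isometry*, with an appendix by S. Arnt, T. Pillon and A. Valette, arXiv preprint, 2014.

[Ch] I. Chatterji, *Introduction to the rapid decay property*, Contemp. Math. **691** (2017).

[CPS] I. Chatterji, C. Pittet and L. Saloff-Coste, *Connected Lie groups and property RD*, Duke Math. J. **137** (2007).

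[CR] I. Chatterji and K. Ruane, *Some geometric groups with rapid decay*, Geom. Funct. Anal. **15** (2005).

[CM] A. Connes and H. Moscovici, *Cyclic cohomology, the Novikov conjecture and hyperbolic groups*, Topology **29** (1990).

[DL] R. Diestel and I. Leader, *A conjecture concerning a limit of non-Cayley graphs*, J. Algebraic Combin. **14** (2001).

[Dy] A. Dyubina, *Instability of the virtual solvability and the property of being virtually torsion-free for quasi-isometric groups*, Internat. Math. Res. Notices (2000).

[Ha] U. Haagerup, *An example of a non nuclear C\*-algebra, which has the metric approximation property*, Invent. Math. **50** (1979).

[dlH] P. de la Harpe, *Groupes hyperboliques, algèbres d'opérateurs et un théorème de Jolissaint*, C. R. Acad. Sci. Paris Sér. I **307** (1988).

[Je] J. W. Jenkins, *Symmetry and nonsymmetry in the group algebras of discrete groups*, Pacific J. Math. **32** (1970).

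[Ji] R. Ji, *Smooth dense subalgebras of reduced group C\*-algebras, Schwartz cohomology of groups, and cyclic cohomology*, J. Funct. Anal. **107** (1992).

[Jo 1] P. Jolissaint, *Rapidly decreasing functions in reduced C\*-algebras of groups*, Trans. Amer. Math. Soc. **317** (1990).

[Jo 2] P. Jolissaint, *K-theory of reduced C\*-algebras and rapidly decreasing functions on groups*, K-Theory **2** (1989).

[La 1] V. Lafforgue, *A proof of property (RD) for cocompact lattices of $SL(3,\mathbb R)$ and $SL(3,\mathbb C)$*, J. Lie Theory **10** (2000).

[La 2] V. Lafforgue, *K-théorie bivariante pour les algèbres de Banach et conjecture de Baum–Connes*, Invent. Math. **149** (2002).

[LM] I. J. Leary and A. Minasyan, *Commensurating HNN extensions: nonpositive curvature and biautomaticity*, Geom. Topol. **25** (2021).

[Pe] M. Perrone, *Radial rapid decay property for cocompact lattices*, J. Funct. Anal. **256** (2009).

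[Sa] M. Sapir, *The rapid decay property and centroids in groups*, J. Topol. Anal. **7** (2015).

[Sc] L. B. Schweitzer, *Dense m-convex Fréchet subalgebras of operator algebra crossed products by Lie groups*, Internat. J. Math. **4** (1993); arXiv:funct-an/9211010.

[St] J. Stallings, *A finitely presented group whose 3-dimensional integral homology is not finitely generated*, Amer. J. Math. **85** (1963).

[Va] A. Valette, *Introduction to the Baum–Connes Conjecture*, Birkhäuser, 2002.

[Wo] W. Woess, *Lamplighters, Diestel–Leader graphs, random walks, and harmonic functions*, Combin. Probab. Comput. **14** (2005).
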